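\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\de}{\partial}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ddbar}{i\partial\overline\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\ul}[1]{\underline{#1}}
\newcommand{\ti}[1]{\tilde{#1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rk}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Analytic estimates for collapsing K\"ahler metrics]{Analytic estimates for collapsing K\"ahler metrics with prescribed volume form}
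\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove uniform estimates of all orders for solutions of the complex Monge-Amp\`ere equation that collapse the fibers of a proper K\"ahler submersion over a ball. The fibers and the volume form are arbitrary. We only assume that the solution is bounded below by a metric on the base, or else that its potential is $C^0$ close to a smooth solution of the limit equation. Boundedness of the potential is not enough. For real-analytic data the $k$-th derivatives are bounded by $C^{k+1}k!$, and the adiabatic expansion of the metric has an exponentially small remainder of the optimal order. As an application, on every compact K\"ahler fiber space and for every smooth volume form, the metrics given by Yau's theorem collapse smoothly away from the singular fibers. For Ricci-flat metrics, where smooth collapsing is a theorem of Hein-Tosatti, the convergence is real-analytic.
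\end{abstract}

\maketitle

\section{Introduction}

Yau's theorem \cite{Ya} attaches to each K\"ahler class on a compact K\"ahler manifold a unique metric whose volume form is a constant multiple of a given one. This paper concerns the regularity of these metrics when the manifold fibers holomorphically over a space of smaller dimension and the class shrinks the fibers to size $\sqrt\ve$. The Monge-Amp\`ere equation loses uniform ellipticity as $\ve\to0$, and one wants to know which estimates survive. For Ricci-flat metrics, Hein-Tosatti \cite{HT1} proved a uniform $C^\alpha$ estimate away from the singular fibers, and $C^\infty$ estimates for isotrivial fibrations. They later obtained $C^\infty$ estimates without isotriviality \cite{HT2}. Both papers require Calabi-Yau fibers, a volume form that is Ricci-flat along the fibers, and a two-sided bound on the metric. We remove the first two assumptions, weaken the third, and strengthen the conclusion from smooth to real-analytic. As in \cite{HT1}, the main results are local on the base.

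\subsection{Estimates on an arbitrary K\"ahler submersion}\label{s:setup}
Let $B\subset\C^m$ be a ball and let $\beta=\ddbar|z|^2$. Let $f:X\to B$ be a proper surjective holomorphic submersion with connected $n$-dimensional fibers $X_z$, where $m,n\geq1$. Put $N=m+n$ and $X_K=f^{-1}(K)$. Fix a K\"ahler form $\omega_X$ and a smooth positive volume form $\mu$ on $X$. We omit $f^*$ from the notation, and compute $C^k$ norms on compact sets in a fixed finite holomorphic atlas. We study smooth solutions $u$ of
\begin{equation}\label{ma}
\omega=\ve\omega_X+\ddbar u>0,\qquad \omega^N=\ve^n\mu .
\end{equation}
A constant factor $c$ on the right-hand side can be removed by multiplying $\omega,u,\ve$ by $c^{-1/m}$. Thus \eqref{ma} includes the equations of \cite[Thms 1.1 and 1.4]{HT1}, with $\ve$ comparable to $e^{-t}$.

Let $V=\int_{X_z}\omega_X^n$, and write $\ul u=V^{-1}f_*(u\,\omega_X^n)$ for the fiber average of a function. We split a solution into its base and fiber parts:
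\begin{equation}\label{split}
u=\ul u+\ve v,\qquad \omega=\ul\omega+\ve(\omega_X+\ddbar v),\qquad \ul\omega=\ddbar\ul u .
\end{equation}
All constants below may depend on $(f,\omega_X,\mu)$, but not on $\ve$ or $u$.

\begin{theorem}\label{t:main}
For every $A\geq1$ and every compact $K\subset B$ there are $\ve_0>0$ and constants $C_k$ with the following property. If $u$ solves \eqref{ma} with $\ve\leq\ve_0$ and
\begin{equation}\label{onesided}
\omega\geq A^{-1}\beta\quad\text{on }X,
\end{equation}
then on $X_K$ we have
\begin{gather}
C_0^{-1}(\beta+\ve\omega_X)\leq\omega\leq C_0(\beta+\ve\omega_X),\qquad \ul\omega\geq C_0^{-1}\beta,\label{twosided}\\
\|\ul\omega\|_{C^k(K)}+\|v\|_{C^k(X_K)}+\|\omega\|_{C^k(X_K)}\leq C_k\quad\text{for all }k\geq0.\label{ck}
\end{gather}
If $\omega_X$ and $\mu$ are real-analytic, then one can take $C_k=C^{k+1}k!$.
\end{theorem}

Ricci-flat K\"ahler metrics are real-analytic, so the last assertion applies in the setting of \cite{HT1,HT2} with no further hypothesis.

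We will deduce Theorem \ref{t:main} from a statement in which nothing is assumed about the metric. Define a volume form on $B$ by $\nu=\big(\binom Nm V\big)^{-1}f_*\mu$. The formal limit of \eqref{ma} is
\begin{equation}\label{limit}
\ddbar u_0>0,\qquad(\ddbar u_0)^m=\nu\quad\text{on }B.
\end{equation}

\begin{theorem}\label{t:eps}
Let $u_0$ be a smooth solution of \eqref{limit} and let $K\subset B$ be compact. There are $\delta>0$ and constants $C_k$ such that \eqref{twosided} and \eqref{ck} hold for every solution of \eqref{ma} with
\begin{equation*}
\ve\leq\delta,\qquad \sup\nolimits_X|u-u_0|\leq\delta .
\end{equation*}
If $\omega_X$ and $\mu$ are real-analytic, then one can take $C_k=C^{k+1}k!$.
\end{theorem}

Both hypotheses are necessary, up to shrinking the ball. This is obvious for \eqref{onesided}. For Theorem \ref{t:eps}, we show in Section \ref{s:one} that any sequence of solutions with $\ve\to0$ satisfying \eqref{onesided} subconverges uniformly, modulo pluriharmonic functions, to a smooth solution of \eqref{limit}. One could still hope for interior estimates that depend only on $\sup|u|$. These fail for every $m$ and every fiber, even if $u$ converges to a smooth solution of \eqref{limit} in all $L^p$ with $p<\infty$.

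\begin{rk}\label{r:well}
Let $(Y,\omega_Y)$ be a compact K\"ahler manifold, $X=B_1(0)\times Y$, $\omega_X=\beta+\omega_Y$ and $\mu=\omega_X^N$. Then $u_0=|z|^2-1$ solves \eqref{limit}. Write $\omega=\ve\omega_Y+\ddbar u'$ with $u'=u+\ve|z|^2$. Let $\phi\leq0$ be $\omega_Y$-psh and smooth except for a logarithmic pole at $y_0$. Let $\kappa$ be smooth and convex, with $\kappa(s)=-3$ for $s\leq-4$ and $\kappa(s)=s$ for $s\geq-2$. Then $\phi_\ve=\kappa(\ve^2\phi)$ is smooth and $\ve^2\omega_Y$-psh, so $\phi_\ve+(1-\ve)^{-n/m}u_0$ is a subsolution of the Dirichlet problem for $u'$ with boundary values $\phi_\ve$. A smooth solution therefore exists \cite[Thm A]{Bo}, and by the maximum principle
$$\phi_\ve+(1-\ve)^{-n/m}u_0\leq u'\leq u_0 .$$
Hence $u$ stays bounded as $\ve\to0$, and tends to $u_0$ off $\{y=y_0\}$. But $u'(\cdot,y_0)$ is psh, so it is at most $-3$. Thus the oscillation of $v$ on every fiber is at least $(2-o(1))/\ve$.
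\end{rk}

\subsection{Exponentially accurate asymptotics}
By Yau's theorem on each fiber and the implicit function theorem, there is a unique smooth function $\rho$ on $X$ such that
\begin{equation}\label{rho}
\omega_F=\omega_X+\ddbar\rho\ \text{ is positive on the fibers},\qquad\tbinom Nm\,\nu\wedge\omega_F^n=\mu,\qquad\ul\rho=0 .
\end{equation}
In the Calabi-Yau case $\omega_F$ is the usual semi-Ricci-flat form. Given a K\"ahler form $\alpha$ on an open subset of $B$, there is a unique formal series $\hat v=\sum_{j\geq0}\tau^jv_j[\alpha]$, with $v_0=\rho$ and $\ul{v_j}=0$, such that
\begin{equation}\label{formal}
(\alpha+\tau(\omega_X+\ddbar\hat v))^N/\mu\quad\text{is constant on each fiber, to all orders in }\tau .
\end{equation}
Indeed, the coefficient of $\tau^{n+j}$ prescribes the fiberwise $\omega_F$-Laplacian of $v_j$, up to a constant, in terms of $\alpha$ and $v_0,\dots,v_{j-1}$.

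\begin{theorem}\label{t:exp}
In the situation of Theorem \ref{t:main} or \ref{t:eps}, suppose that $\omega_X$ and $\mu$ are real-analytic. Then for every $k$ there is a constant $C$ such that for all $L\geq1$,
\begin{equation}\label{gevrey}
\Big\|v-\sum_{j=0}^{L-1}\ve^jv_j[\ul\omega]\Big\|_{C^k(X_K)}\leq(CL^2\ve)^L .
\end{equation}
In particular, truncating at $L=\lfloor(eC\ve)^{-1/2}\rfloor$ leaves an error $O(e^{-c/\sqrt\ve})$ for some $c>0$.
\end{theorem}

So the base form $\ul\omega$ determines the whole metric up to an exponentially small error. In the product setting of \cite[Thm 1.1]{HT1}, with $\omega_X=\beta+\omega_Y$, all the $v_j$ vanish. Hence $\omega$ differs from the product metric $(\ul\omega+\ve\beta)+\ve\omega_Y$ by $O(e^{-c/\sqrt\ve})$ in $C^k$. This sharpens the bounds in collapsing $C^k$ norms proved there, since passing to those norms costs only a power of $\ve$.

\begin{rk}\label{r:sharp}
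The order $e^{-c/\sqrt\ve}$, which is suggested by the linear model in \cite[Rmk 1.8]{HT1}, is optimal. Consequently so is the power $L^2$ in \eqref{gevrey}. For $0<ae^x\leq\frac12$ put
$$\phi(x,y)=\max_{p\in\R}\big(py-\tfrac12p^2+\tfrac12x^2-ae^x\cos p\big).$$
This is the partial Legendre transform of a harmonic function of $(x,p)$. It satisfies $\det D^2\phi=1$ and $|D^2\phi|\leq C$, and $\phi-\frac12y^2$ is $2\pi$-periodic in $y$. Let $y$ be the real part of the coordinate on $Y=\C/2\pi\Z[i]$, let $x=\ve^{-1/2}\mathrm{Re}\,z$ on the unit disc, and let $a=\frac12e^{-1/\sqrt\ve}$. Then $\omega=\ve\,\ddbar\phi$ solves \eqref{ma} for flat product data and satisfies \eqref{onesided}. All $v_j$ vanish, while the values of $v$ at $y=0$ and $y=\pi$ differ by $2ae^x=e^{-(1-\mathrm{Re}\,z)/\sqrt\ve}$.
\end{rk}

\subsection{Compact fiber spaces}\label{s:glob}
Now let $(X,\omega_X)$ be a compact connected K\"ahler manifold of dimension $N=m+n$. Let $f:X\to B$ be a surjective holomorphic map with connected fibers onto a reduced, irreducible, compact K\"ahler space $(B,\omega_B)$ of dimension $m$. Let $D\subset B$ be the union of the singular points and the critical values, and put $B^\circ=B\setminus D$ and $X^\circ=f^{-1}(B^\circ)$. Let $\mu$ be any smooth positive volume form on $X$. Define $\nu$ and $\omega_F$ over $B^\circ$ as above, and scale $\mu$ so that $\int\nu=\int\omega_B^m$. Yau's theorem provides K\"ahler metrics
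\begin{equation}\label{global}
\omega_\ve=\omega_B+\ve\omega_X+\ddbar\psi_\ve,\qquad\omega_\ve^N=c_\ve\ve^n\mu,
\end{equation}
where $c_\ve\to1$ as $\ve\to0$.

\begin{theorem}\label{t:global}
There is a K\"ahler metric $\omega_0=\omega_B+\ddbar\psi_0$ on $B^\circ$, with $\psi_0$ bounded and $\omega_0^m=\nu$, such that the following holds for every compact $K\subset B^\circ$ as $\ve\to0$. The metrics $\omega_\ve$ are uniformly equivalent to $\omega_B+\ve\omega_X$ on $X_K$, they converge to $\omega_0$ in $C^\infty(X_K)$, and $\ve^{-1}\omega_\ve|_{X_z}\to\omega_F|_{X_z}$ smoothly, uniformly for $z\in K$. If $\mu$ is real-analytic, then there is a constant $C$ such that
\begin{equation}\label{anconv}
\lim_{\ve\to0}\ \sup_{k\geq0}\ \frac{\|\omega_\ve-\omega_0\|_{C^k(X_K)}}{C^k\,k!}=0 .
\end{equation}
If $\omega_X$ is real-analytic too, then \eqref{gevrey} holds over small balls in $B^\circ$.
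\end{theorem}

Taking $\omega_X$ Ricci-flat and $\mu$ proportional to $\omega_X^N$ gives the following.

\begin{corollary}
On a compact Calabi-Yau fiber space, the Ricci-flat metrics in the classes $[f^*\omega_B+\ve\omega_X]$ converge away from the singular fibers in the real-analytic sense \eqref{anconv}, and their adiabatic expansion is accurate to order $e^{-c/\sqrt\ve}$.
\end{corollary}

We do not estimate how the constants grow near the singular fibers.

\subsection{Previous work}
For Ricci-flat metrics, Gross-Wilson \cite{GW} described the collapse of generic elliptic $K3$ surfaces by gluing, with exponentially small errors. In all dimensions, the two-sided bound \eqref{twosided} is due to Tosatti \cite{To}, and $C^0$ convergence to Tosatti-Weinkove-Yang \cite{TWY}. Smooth convergence was proved in \cite{GTZ} for abelian fibrations, in \cite{HT1} for isotrivial ones, and in \cite{HT2} in general, together with an asymptotic expansion. For flat or isotrivial fibers the remainder was known to be smaller than every power of $\ve$; see \cite[Appendix]{DJZ} and \cite[\S1.4]{HT2}.

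Very recently, Jian-Shi \cite{JS} found a much shorter route from $C^0$ convergence of the metrics to $C^\infty$ estimates and to expansions of every finite order. They treat cscK metrics on Calabi-Yau fibrations, and point out that their arguments also apply to Ricci-flat metrics. The weighted norms of our Section \ref{s:high}, and the device of expanding relative to $\ul\omega$, appear in their paper. Formal adiabatic expansions go back to Fine \cite{Fi}. The estimates of \cite{HT1,HT2,JS} do not control the growth of the constants in $k$ or $L$.

For general $\mu$ the Ricci curvature of $\omega$ has size $\ve^{-1}$ along the fibers and has no sign. Then neither the Schwarz lemma argument of \cite{To} nor the Liouville theorem on cylinders \cite{He,LLZ} used in \cite{HT1,HT2} applies. To our knowledge, even the uniform equivalence in Theorem \ref{t:global} is new in this generality. Our substitute is a small perturbation argument in the style of Savin \cite{Sa}. Savin's theorem was applied to collapsing Calabi-Yau metrics by Y.~Li \cite{Li}, and Li-Tosatti \cite{LT} adapted its proof to obtain convergence of Ricci-flat metrics near intermediate complex structure limits. Proposition \ref{p:c0} follows the same strategy.

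\subsection{Overview of the proofs}
At every scale between $1$ and $\sqrt\ve$ we approximate $u-\ve\rho$ by a quadratic polynomial on the base. The normalized errors converge to harmonic functions on the base. We prove this by integrating by parts in the Monge-Amp\`ere equation, so that curvature never enters. At scale $\sqrt\ve$ the geometry is bounded, and Savin's theorem shows that $\omega$ is $C^0$ close to its model.

We then bound one weighted Sobolev norm of the solution. To get all higher derivatives at once, we pull the equation back by a finite-dimensional family of diffeomorphisms that map fibers to fibers, and let the parameters become complex. This is Angenent's parameter trick \cite{An}, in the localized form of \cite{EPS}. The point here is that the radius of holomorphy is independent of $\ve$. Theorem \ref{t:exp} follows by iterating the fiberwise Monge-Amp\`ere equation on shrinking complex domains, as in Neishtadt's work on averaging \cite{Ne}.

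\subsection{Organization of the paper}
Sections \ref{s:c0} and \ref{s:high} prove Theorem \ref{t:eps}. Theorems \ref{t:main}, \ref{t:exp} and \ref{t:global} are proved in Sections \ref{s:one}, \ref{s:exp} and \ref{s:compact}, respectively. Until Section \ref{s:compact} we work in the setting of Section \ref{s:setup}. We write $\Delta_\omega=\tr_\omega\ddbar$.

\section{From potentials to metrics}\label{s:c0}

\subsection{An energy lemma}
We start with a De Giorgi-Stampacchia estimate. What matters is that the conclusion does not involve the volume factor $a$.

\begin{lemma}\label{l:dg}
Let $(\Omega,\omega_\Omega)$ be a K\"ahler manifold of dimension $N\geq2$ on which $\|\phi\|_{L^{2N/(N-1)}}\leq\Lambda\|\nabla\phi\|_{L^2}$ for all compactly supported $\phi$. Let $\omega_1$ and $\omega_2=\omega_1\pm\ddbar w$ be K\"ahler forms, where $\{w>0\}\Subset\Omega$. Suppose that for some $a,b>0$,
$$\omega_1\leq\Lambda\omega_\Omega,\qquad\omega_1^N\geq\Lambda^{-1}a\,\omega_\Omega^N,\qquad|\omega_2^N-\omega_1^N|\leq ab\,\omega_\Omega^N .$$
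Then $\sup w\leq C(N,\Lambda)\,b\,\mathrm{Vol}\{w>0\}^{1/N}$.
\end{lemma}

\begin{proof}
For $s\geq0$ let $w_s=\max(w-s,0)$. The form $T=\sum_j\omega_1^j\wedge\omega_2^{N-1-j}$ is closed, and $T\geq\omega_1^{N-1}$. By Stokes' theorem,
\begin{equation}\label{energy}
\frac1N\int|\de w_s|^2_{\omega_1}\omega_1^N\leq\int i\de w_s\wedge\db w_s\wedge T=\mp\int w_s(\omega_2^N-\omega_1^N).
\end{equation}
Hence $\|\nabla w_s\|_{L^2}^2\leq Cb\|w_s\|_{L^1}$ with respect to $\omega_\Omega$. Put $y(s)=\|w_s\|_{L^1}$, so that $-y'(s)=\mathrm{Vol}\{w>s\}$ as a right derivative. The H\"older and Sobolev inequalities give $y\leq Cb(-y')^{1+1/N}$. Integrating this differential inequality, we find that $y$ vanishes once $s\geq(N+1)(Cb)^{N/(N+1)}y(0)^{1/(N+1)}$. Finally, $y(0)\leq Cb\,\mathrm{Vol}\{w>0\}^{1+1/N}$.
\end{proof}

\subsection{Improvement of flatness}
By \eqref{rho}, for bounded $(1,1)$-forms $\alpha$ on the base we have
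\begin{equation}\label{vol}
(\alpha+\ve\omega_F)^N=\ve^n\big(\alpha^m/\nu+O(\ve)\big)\mu
\end{equation}
over compact sets. If $\alpha$ is uniformly positive and $\ve$ is small, then $\alpha+\ve\omega_F$ is uniformly equivalent to $\beta+\ve\omega_X$ there. Call a real polynomial $Q$ of degree at most $2$ on $\C^m$ \emph{admissible at $z$} if $\ddbar Q>0$ and $(\ddbar Q)^m=\nu(z)$.

\begin{lemma}\label{l:flat}
Let $K\subset B$ be compact and $\Lambda\geq1$. There are $\theta\in(0,\frac12)$, $C_1$ and $\delta_0\in(0,\theta^2)$ with the following property. Let $Q$ be admissible at $z\in K$, with $\Lambda^{-1}\beta\leq\ddbar Q\leq\Lambda\beta$. Let
$$0<\delta\leq\delta_0,\qquad 0<r\leq\delta_0\delta,\qquad\ve\leq\delta_0r^2 .$$
If $u$ solves \eqref{ma} and $|u-\ve\rho-Q|\leq\delta r^2$ over $B_r(z)$, then there is a $Q'$, admissible at $z$, with
$$|\ddbar(Q'-Q)|\leq C_1\delta,\qquad|u-\ve\rho-Q'|\leq\tfrac12\delta(\theta r)^2\ \text{ over }B_{\theta r}(z).$$
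\end{lemma}

\begin{proof}
The constants $\theta$ and $C_1$ depend only on $m,\Lambda$ and are specified at the end. If no $\delta_0$ works, there is a sequence of counterexamples with $\delta_i\to0$, $r_i=o(\delta_i)$ and $h_i=\sqrt{\ve_i}/r_i\to0$. We may assume that $z_i\to z_\infty$. Trivialize $X$ smoothly and put $z=z_i+r_i\zeta$, so that we work on $B_1\times Y$ with $Y=X_{z_\infty}$. We may assume that the forms $\alpha_i=r_i^{-2}\ddbar Q_i$, which have constant coefficients in $\zeta$, converge to some $\alpha$. Define
$$w_i=\frac{u_i-\ve_i\rho-Q_i}{\delta_ir_i^2},\qquad\hat\omega_i=\alpha_i+h_i^2\omega_F,\qquad\ti\omega_i=r_i^{-2}\omega_i=\hat\omega_i+\delta_i\ddbar w_i .$$
Then $|w_i|\leq1$, and by \eqref{vol},
\begin{equation}\label{ratio}
\ti\omega_i^N/\hat\omega_i^N=1+O(r_i+\ve_i)=1+o(\delta_i).
\end{equation}
The metric $\hat\omega_i$ is uniformly equivalent to a Riemannian product $g_{\C^m}+h_i^2g_Y$. The measures $dV_i=h_i^{-2n}\hat\omega_i^N$ converge uniformly to $\binom Nm\alpha^m\wedge(\omega_F|_Y)^n$. If $\chi$ is a smooth function of $\zeta$, then $d\chi$ and $\ddbar\chi$ have locally bounded $\hat\omega_i$-norm, and $\Delta_{\hat\omega_i}\chi\to\Delta_\alpha\chi$ locally uniformly.\medskip

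\noindent\emph{Claim 1.} A subsequence of $w_i$ converges in $L^2_{\rm loc}$ to a function $w_\infty$ of $\zeta$ alone.\medskip

By \eqref{ratio} and the arithmetic-geometric mean inequality, $\Delta_{\hat\omega_i}w_i\geq-o(1)$. Multiply by $\chi^2(1+w_i)$, where $\chi\in C_c^\infty(B_1)$, and integrate by parts. This gives $\int\chi^2|dw_i|^2_{\hat\omega_i}dV_i\leq C$. So $w_i$ is bounded in $W^{1,2}_{\rm loc}$ for a fixed metric, and its fiber derivatives are $O(h_i)$ in $L^2_{\rm loc}$. The claim follows from Rellich's theorem.\medskip

\noindent\emph{Claim 2.} $\Delta_\alpha w_\infty=0$.\medskip

Let $S_j=\ti\omega_i^j\wedge\hat\omega_i^{N-j}/\hat\omega_i^N$. For $1\leq j\leq N$ and $\chi\in C_c^\infty(B_1)$,
\begin{equation}\label{cln}
\int\chi(S_j-S_{j-1})\,dV_i=\delta_ih_i^{-2n}\int w_i\,\ddbar\chi\wedge\ti\omega_i^{j-1}\wedge\hat\omega_i^{N-j}.
\end{equation}
The right-hand side is $O(\delta_i\int_{{\rm supp}\,\chi}S_{j-1}dV_i)$. By induction on $j$, $\int\chi(S_j-1)dV_i\to0$ for all $\chi$. Maclaurin's inequality gives $S_j\geq S_N^{j/N}\geq1-o(1)$, so $S_j\to1$ in $L^1_{\rm loc}$ for all $j$. In particular the eigenvalues of $\ti\omega_i$ with respect to $\hat\omega_i$ tend to $1$ in measure. Since $|\ti\omega_i^j|_{\hat\omega_i}\leq CS_j$, Vitali's theorem shows that $|\ti\omega_i^j-\hat\omega_i^j|_{\hat\omega_i}\to0$ in $L^1_{\rm loc}$. Now sum \eqref{cln} over $j$, divide by $\delta_i$ and use \eqref{ratio}. We get $\int w_i\,\Delta_{\hat\omega_i}\chi\,dV_i\to0$, which proves the claim.\medskip

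\noindent\emph{Claim 3.} $w_i\to w_\infty$ uniformly on $B_{1/2}\times Y$.\medskip

Let $\xi(\zeta)\geq0$ be smooth, equal to $0$ on $B_{1/2}$ and to $3$ outside $B_{3/4}$. For $s>0$ and either sign put
$$w=\delta_i\big(\pm(w_i-w_\infty)-\xi-s\big),\qquad\omega_1=\hat\omega_i+\delta_i\ddbar(w_\infty\pm\xi).$$
Then $\ti\omega_i=\omega_1\pm\ddbar w$. The set $\{w>0\}$ lies over $B_{3/4}$, and its volume tends to $0$ by Claim 1. Apply Lemma \ref{l:dg} on $B_{7/8}\times Y$ with $a=h_i^{2n}$ and $b=C\delta_i$. For $\omega_\Omega$ we take $r_i^{-2}\beta+\omega_X$, which is uniformly equivalent to a fixed metric. We obtain $w\leq o(\delta_i)$. The claim follows because $s$ is arbitrary.\medskip

Let $P$ be the second-order Taylor polynomial of $w_\infty$ at $0$. Since $w_\infty$ is harmonic and $|w_\infty|\leq1$, we have $|\ddbar P|\leq C_2$ and $|w_\infty-P|\leq C_2|\zeta|^3$ on $B_{1/2}$, with $C_2=C_2(m,\Lambda)\geq1$. Take $\theta=1/(4C_2)$ and $C_1=C_2+1$. As $\Delta_\alpha P=0$, we have $(\alpha_i+\delta_i\ddbar P)^m=(1+o(\delta_i))\alpha_i^m$. So there are $t_i\to0$ for which $Q_i'=Q_i+\delta_ir_i^2(P+t_i|\zeta|^2)$ is admissible at $z_i$. By Claim 3, $Q_i'$ satisfies the conclusion for large $i$, a contradiction.
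\end{proof}

\subsection{Convergence of the metrics}
We use Savin's theorem in the following form. \emph{Let $\Phi_i,\Phi_\infty$ be smooth and strictly psh on a ball in $\C^N$. If $\Phi_i\to\Phi_\infty$ uniformly and $(\ddbar\Phi_i)^N\to(\ddbar\Phi_\infty)^N$ smoothly, then $\Phi_i\to\Phi_\infty$ in $C^2_{\rm loc}$.} Indeed, on a smaller ball the implicit function theorem for the Dirichlet problem gives $\Phi_i'\to\Phi_\infty$ in $C^{5,1/2}$ with $(\ddbar\Phi_i')^N=(\ddbar\Phi_i)^N$, and \cite[Thm 1.1]{Sa} applies to $\Phi_i-\Phi_i'$.

\begin{proposition}\label{p:c0}
Let $u_0$ be a smooth solution of \eqref{limit}, and put $\omega^\natural=\ddbar u_0+\ve\omega_F$. For every compact $K\subset B$ and $\eta>0$ there is a $\delta>0$ such that every solution of \eqref{ma} with $\ve\leq\delta$ and $|u-u_0|\leq\delta$ satisfies $|\omega-\omega^\natural|_{\omega^\natural}\leq\eta$ on $X_K$.
\end{proposition}

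\begin{proof}
Let $\ve_i\to0$, let $u_i\to u_0$ uniformly, and let $x_i\to x_\infty$ in $X_K$. It suffices to show that $|\omega_i-\omega_i^\natural|_{\omega_i^\natural}(x_i)\to0$. Choose $\Lambda$ with $2\Lambda^{-1}\beta\leq\ddbar u_0\leq\frac12\Lambda\beta$ on $K$. Let $Q_i$ be the second-order Taylor polynomial of $u_0$ at $z_i=f(x_i)$. Choose $r_i\to0$ so slowly that $\ve_i+\sup|u_i-u_0|=o(r_i^2)$. Then $|u_i-\ve_i\rho-Q_i|\leq\delta_ir_i^2$ over $B_{r_i}(z_i)$ for some $\delta_i\to0$, and we may take $\delta_i\geq r_i/\delta_0$.

Apply Lemma \ref{l:flat} repeatedly, replacing $(r,\delta)$ by $(\theta r,\delta/2)$, for as long as $\ve_i\leq\delta_0r^2$. The condition $r\leq\delta_0\delta$ persists. The complex Hessians move by at most $2C_1\delta_i$ in total, so they keep the required bounds. We stop at a radius $r$ with $\ve_i\leq r^2<\ve_i/\delta_0$. This yields admissible $Q_i'$ with
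\begin{equation}\label{final}
\ddbar(Q_i'-Q_i)\to0,\qquad|u_i-\ve_i\rho-Q_i'|=o(\ve_i)\ \text{ over }B_{\sqrt{\ve_i}}(z_i).
\end{equation}

Take holomorphic coordinates $(z,y)$ near $x_\infty$ and a local potential $\varphi$ of $\omega_F$. Put $z=z_i+\sqrt{\ve_i}\,\zeta$. In the coordinates $(\zeta,y)$, the form $\ve_i^{-1}\omega_i$ has the potential
$$\Phi_i=\sum(Q_i')_{a\bar b}\,\zeta^a\bar\zeta^b+\varphi(z_i+\sqrt{\ve_i}\,\zeta,y)+\ve_i^{-1}(u_i-\ve_i\rho-Q_i').$$
By \eqref{final}, $\Phi_i$ converges uniformly to $\Phi_\infty=\sum(u_0)_{a\bar b}(z_\infty)\zeta^a\bar\zeta^b+\varphi(z_\infty,y)$, which is strictly psh. By \eqref{limit} and \eqref{rho}, $(\ddbar\Phi_i)^N=\ve_i^{-m}\mu$ converges smoothly to $(\ddbar\Phi_\infty)^N$. Savin's theorem gives $\ve_i^{-1}\omega_i\to\ddbar\Phi_\infty$ locally uniformly, and $\ve_i^{-1}\omega_i^\natural$ has the same limit.
\end{proof}

\section{Higher-order and analytic estimates}\label{s:high}

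In this section we prove Theorem \ref{t:eps}. By the \emph{analytic case} we mean that $\omega_X$ and $\mu$ are real-analytic. It suffices to prove the estimates near a given point of $K$, which we take to be $0$.

\subsection{The rescaled equation}
Let $Y=X_0$. Trivialize $X$ near $Y$ by lifting the rays from $0$ orthogonally to the fibers with respect to $\omega_X$. Put $\rho_0=\rho|_Y$, extended independently of $z$, and $\omega_Y=\omega_F|_Y$. Fix vector fields $Z_1,\dots,Z_d$ that span $TY$ at each point, and $1$-forms $\vartheta^p$ with $\sum_p\vartheta^p(\xi)Z_p=\xi$ for all $\xi\in TY$. In the analytic case the trivialization is analytic, and so is $\rho_0$, since it solves an analytic elliptic equation on $Y$. We then choose $Z_p$ and $\vartheta^p$ analytic as well, for example by taking the $Z_p$ to be gradients of Laplace eigenfunctions.

Let $Q$ be the second-order Taylor polynomial of $u_0$ at $0$. For a small $r>0$ and $\ve\leq r^2$ put
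$$z=r\zeta,\qquad h=\sqrt\ve/r\in(0,1],\qquad w=r^{-2}(u-Q-\ve\rho_0).$$
We work on $B_1\times Y$ in the variable $\zeta$, with a fixed product metric. The form $\alpha=r^{-2}\ddbar Q$ has constant coefficients independent of $r$, and
$$r^{-2}\omega=\omega_*+\ddbar w,\qquad\omega_*=\alpha+h^2(\omega_X+\ddbar\rho_0).$$
Let $\de_a$ denote the real coordinate vector fields of $\zeta$. With the weights of \cite[\S3]{JS}, define the vector-valued function
$$\D w=\big(w,\ \de_aw,\ \de_a\de_bw,\ h^{-1}\de_aZ_pw,\ h^{-2}Z_pw,\ h^{-2}Z_pZ_qw\big).$$
If a $2$-form $\gamma$ has components $\gamma^{(j)}$ with $j$ fiber indices, put $[\gamma]=\gamma^{(0)}+h^{-1}\gamma^{(1)}+h^{-2}\gamma^{(2)}$. Then $|[\gamma]|$ is comparable to the length of $\gamma$ with respect to $r^{-2}\omega^\natural$. Also $[\gamma]^N=h^{-2n}\gamma^N$, so \eqref{ma} becomes
\begin{equation}\label{ma2}
([\omega_*]+[\ddbar w])^N=r^{-2m}\mu .
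\end{equation}

In this section $O(r)$ denotes a polynomial in $h$ whose coefficients are tensors on $\overline B_1\times Y$, independent of $u$, with $C^l$ norms at most $C_lr$ for all $l$. In the analytic case these tensors are analytic. We define $O(1)$ in the same way. With $\omega_P=\alpha+\omega_Y$, equations \eqref{limit} and \eqref{rho} give
$$[\omega_*]=\omega_P+O(r),\qquad r^{-2m}\mu=(1+O(r))\,\omega_P^N .$$
Let $J$ be the complex structure of $X$ and $J_P$ that of the product $B_1\times Y$. Since $f$ is holomorphic, $J-J_P$ takes values in $TY$, and the $1$-forms $\kappa^p=\vartheta^p\circ(J-J_P)$ are $O(r)$. From $\ddbar w=-\frac12d(dw\circ J)$ we get
$$\ddbar w=i\de_P\db_Pw-\tfrac12\sum_p\big(d(Z_pw)\wedge\kappa^p+(Z_pw)\,d\kappa^p\big).$$
In the sum, $\de_aZ_pw$ occurs only in components with at most one fiber index. Hence
$$[\ddbar w]=[i\de_P\db_Pw]+O(r)\cdot\D w=O(1)\cdot\D w .$$
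Expanding \eqref{ma2}, and writing $\Delta_Y=\Delta_{\omega_Y}$, we arrive at
\begin{equation}\label{pde}
-(\Delta_\alpha+h^{-2}\Delta_Y)w=G(w):=a_0+a_1\cdot\D w+\sum_{j=2}^Na_j\cdot[\ddbar w]^j,
\end{equation}
where $a_0,a_1=O(r)$ and $a_j=O(1)$.

Given $\eta>0$, choose first $r$ and then the number $\delta$ of Theorem \ref{t:eps} sufficiently small. Since $u_0-Q$ vanishes to third order and $[r^{-2}\omega^\natural-\omega_*]$ has size at most $Cr$, Proposition \ref{p:c0} ensures that
\begin{equation}\label{small}
r\leq\eta,\qquad|w|+|[\ddbar w]|\leq\eta\quad\text{on }B_1\times Y .
\end{equation}
Below, constants $C$ are independent of $h,r,\eta$, while $C_r$ may depend on $r$.

\subsection{A Sobolev estimate}
Regard $B_1$ as a subset of the torus $T=\R^{2m}/4\Z^{2m}$. Fix a smooth function $\lambda\geq0$ on $T$ that vanishes on $B_1$ but not identically. On $M=T\times Y$ put
$$P_h=\lambda-\Delta_\alpha-h^{-2}\Delta_Y .$$

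\begin{lemma}\label{l:lin}
For each $l\geq0$ the operator $P_h:W^{l+2,2}(M)\to W^{l,2}(M)$ is invertible, and $\|\D U\|_{W^{l,2}}\leq C_l\|P_hU\|_{W^{l,2}}$ for all $h\in(0,1]$.
\end{lemma}

\begin{proof}
Let $0<\sigma_1\leq\sigma_2\leq\cdots$ be the eigenvalues of $\lambda-\Delta_\alpha$ on $T$, and let $0=\tau_0<\tau_1\leq\cdots$ be those of $-\Delta_Y$. Expand $U$ in products of eigenfunctions, with coefficients $U_{ij}$. Then $\|U\|^2_{W^{l,2}}$ is comparable to $\sum(\sigma_i+\tau_j)^l|U_{ij}|^2$, and $P_h$ multiplies $U_{ij}$ by $\sigma_i+h^{-2}\tau_j$. Since $Z_p$ annihilates constants and $\tau_1>0$, a function $\phi$ on $Y$ with coefficients $\phi_j$ satisfies
$$\|Z_p\phi\|^2_{W^{b,2}}\leq C\sum\tau_j^{b+1}|\phi_j|^2,\qquad\|Z_p\phi\|^2_{W^{b,2}}+\|Z_pZ_q\phi\|^2_{W^{b,2}}\leq C\sum\tau_j^{b+2}|\phi_j|^2$$
for $b\geq0$. Together with the elliptic estimates on $T$, this gives
$$\|\D U\|^2_{W^{l,2}}\leq C\sum(\sigma_i+\tau_j)^l(\sigma_i^2+h^{-2}\sigma_i\tau_j+h^{-4}\tau_j^2)|U_{ij}|^2\leq C\|P_hU\|^2_{W^{l,2}},$$
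as required.
\end{proof}

Fix $k=N+1$, so that $W^{k,2}(M)$ is an algebra contained in $C^0(M)$.

\begin{lemma}\label{l:sob}
If \eqref{small} holds with $\eta$ small enough, then $\|\D w\|_{W^{k,2}(B_{1/2}\times Y)}\leq C\eta$.
\end{lemma}

\begin{proof}
For $\frac12\leq t<1$ and $0\leq l\leq k$ let $E_l(t)=\|\D w\|_{W^{l,2}(B_t\times Y)}$, and let $E_{-1}(t)=\|w\|_{W^{1,2}(B_t\times Y)}$. By \eqref{small}, both $w$ and its Laplacian for the metric $r^{-2}\beta+\omega_X$ are at most $C\eta$ in size. Hence $E_{-1}(\frac34)\leq C\eta$. Moser's inequality
$$\|\phi\psi\|_{W^{l,2}}\leq C(\|\phi\|_{L^\infty}\|\psi\|_{W^{l,2}}+\|\psi\|_{L^\infty}\|\phi\|_{W^{l,2}})$$
and \eqref{small} give $\|G(w)\|_{W^{l,2}(B_t\times Y)}\leq C\eta(1+E_l(t))$.

For $\frac12\leq s<t$ let $\chi(\zeta)$ be a standard cutoff, equal to $1$ on $B_s$ and supported in $B_t$. Then $P_h(\chi w)=\chi G(w)-[\Delta_\alpha,\chi]w$. The commutator has order one, and $\|w\|_{W^{l+1,2}(B_t\times Y)}\leq CE_{l-1}(t)$. So Lemma \ref{l:lin} yields
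$$E_l(s)\leq C\eta E_l(t)+C(t-s)^{-l-2}(\eta+E_{l-1}(t)).$$
Once $C\eta\leq\frac12$, the usual iteration lemma \cite[Lemma 3.4]{HT1} removes the first term on the right. We conclude by induction on $l$.
\end{proof}

\subsection{Complex parameters}

\begin{proposition}\label{p:param}
Suppose that \eqref{small} holds with $\eta$ small enough. Then $\|\D w\|_{C^l(B_{1/5}\times Y)}\leq C_{r,l}$ for all $l$, uniformly in $h$. In the analytic case one can take $C_{r,l}=C_r^{l+1}l!$.
\end{proposition}

\begin{proof}
Fix cutoffs $\chi_1\in C_c^\infty(B_{1/2})$ and $\chi\in C_c^\infty(B_{1/3})$, equal to $1$ on $B_{2/5}$ and $B_{1/4}$ respectively. For functions $U$ on $M$ put
$$\|U\|_h=\|\D U\|_{W^{k,2}(M)},\qquad\mathcal N(U)=P_hU-\chi_1G(U).$$
Let $\ti w=\chi_1w$ and $g=\mathcal N(\ti w)$. By Lemma \ref{l:sob}, $\|\ti w\|_h+\|g\|_{W^{k,2}}\leq C\eta$. By \eqref{pde}, $g$ vanishes on $B_{2/5}\times Y$.

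For small $s=(s',s'')\in\R^{2m}\times\R^d$ and $x=(\zeta,y)\in M$ define
$$\Psi(x,s)=\Big(\zeta+s',\ \exp\big(\textstyle\sum_ps''_pZ_p\big)(y)\Big),\qquad\Phi_s(x)=\Psi(x,\chi(\zeta)s),$$
where $\exp$ is the time-one flow. Then $\Phi_s$ is a diffeomorphism that maps fibers to fibers and is the identity outside $B_{1/3}\times Y$. In particular it preserves $g$, $\lambda$ and $\chi_1$.\medskip

\noindent\emph{Claim.} For all $U$ we have $(\D U)\circ\Phi_s=\Gamma(s)\,\D(U\circ\Phi_s)$, where $\Gamma(s)$ is a matrix of functions on $M$, polynomial in $h$, with $\Gamma(0)={\rm Id}$. Its coefficients are smooth functions of $s$ with values in $C^k(M)$. In the analytic case they extend holomorphically to a complex neighborhood of $s=0$.\medskip

For any vector field $\xi$ we have $(\xi U)\circ\Phi_s=(\Phi_s^*\xi)(U\circ\Phi_s)$. Since $\Phi_s$ maps fibers to fibers, $\Phi_s^*Z_p$ is vertical. So
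$$\Phi_s^*Z_p=Z_p+\sum e_p^qZ_q,\qquad\Phi_s^*\de_a=\de_a+\sum b_a^c\de_c+\sum c_a^qZ_q,$$
where the vertical coefficients are read off with the forms $\vartheta^q$, and $e,b,c$ vanish at $s=0$. Hence $Z_p$ and $Z_pZ_q$ are transformed into combinations of operators of these same two types. Similarly, $\de_aZ_p$ is transformed into a combination of operators of the types $\de Z$, $ZZ$ and $Z$. Therefore no negative power of $h$ occurs in $\Gamma(s)$. Each coefficient has the form $F(x,\chi s,s\otimes\nabla\chi,s\otimes\nabla^2\chi)$, where $F$ is smooth, and is analytic in the analytic case. Substituting complex $s$ into $F$ gives the extension. This proves the claim.\medskip

Let $\mathcal N_s(U)=\mathcal N(U\circ\Phi_s^{-1})\circ\Phi_s$, so that
\begin{equation}\label{moved}
\mathcal N_s(\ti w\circ\Phi_s)=g .
\end{equation}
The expression $\mathcal N(U)$ is a polynomial in $h$ and $\D U$. Its coefficients are smooth, and in the analytic case they are analytic on $B_{2/5}\times Y$. Their pullbacks by $\Phi_s$ therefore depend on $s$ in the same way as $\Gamma(s)$. By the claim, $\mathcal N_s(U)=P_hU-R_s(U)$, where $R_s(U)$ is a polynomial in $h$ and $\D U$ whose coefficients depend smoothly, respectively holomorphically, on $s$ in $C^k(M)$. Here $R_0=\chi_1G$.

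Consider the map
$$\mathcal T_s(U)=P_h^{-1}(g+R_s(U))$$
on the ball $\|U\|_h\leq\kappa\leq1$ in $W^{k+2,2}(M,\C)$. By Lemma \ref{l:lin} and the algebra property, its Lipschitz constant is at most $C(\eta+\kappa)+C_r|s|$, and $\|\mathcal T_s(0)\|_h\leq C\eta+C_r|s|$. Choose $\kappa$ small, then $\eta$ much smaller than $\kappa$, and finally $s_0=s_0(r)$ small. For $|s|<s_0$, the map $\mathcal T_s$ is then a $\frac12$-contraction of the ball, with a unique fixed point $U_s$ in its interior. None of these choices depends on $h$.

All derivatives of $\mathcal T$ in $(s,U)$ are bounded independently of $h$. By the implicit function theorem, the same is true of all derivatives of $s\mapsto U_s$. In the analytic case $U_s$ is a uniform limit of Picard iterates that are holomorphic on the complex ball $|s|<s_0$. So it is holomorphic there, with $\|U_s\|_h\leq\kappa$.

For small real $s$ the claim gives $\|\ti w\circ\Phi_s\|_h\leq C\eta\leq\kappa$. By \eqref{moved} and uniqueness, $U_s=\ti w\circ\Phi_s$. Consequently, for $x\in\overline B_{1/5}\times Y$,
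$$(\D w)(\Psi(x,s))=\big(\Gamma(s)\,\D U_s\big)(x).$$
Since $W^{k,2}\subset C^0$, the $l$-th derivatives of this function at $s=0$ are uniformly bounded. In the analytic case Cauchy's estimates bound them by $C_r^{l+1}l!$. Finally, choose $2n$ of the $Z_p$ that form a basis at $x$, and set the other $s_p''$ to zero. Then $s\mapsto\Psi(x,s)$ is a chart centered at $x$. These charts can be taken from finitely many compact smooth, respectively analytic, families. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:eps}]
Fix $\eta$, then $r$, then $\delta$, as above. Call a family of functions \emph{controlled} if it obeys bounds of the type in Proposition \ref{p:param}. Then $u=Q+\ve\rho_0+r^2w$ is controlled, and so is
$$Z_pv=\ve^{-1}Z_pu=Z_p\rho_0+h^{-2}Z_pw .$$
Fix $y_0\in Y$ and let $v'=v-v(\cdot,y_0)$. Its base derivatives vanish at $y_0$, so integration along paths in $Y$ shows that $v'$ is controlled. Hence so are $v=v'-\ul{v'}$ and $\ul u=u-\ve v$. This proves \eqref{ck} near $0$, and finitely many such neighborhoods cover $K$. The first part of \eqref{twosided} follows from Proposition \ref{p:c0}. The second follows from the first and \eqref{split}, after decreasing $\delta$.
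\end{proof}

\section{Estimates from a one-sided bound}\label{s:one}

\begin{proof}[Proof of Theorem \ref{t:main}]
Choose balls $K\subset B'\Subset B''\Subset B$. By \eqref{onesided}, $\beta^m\wedge\omega^n\leq A^m\ve^n\mu$. So the volume forms of the metrics $\ve^{-1}\omega|_{X_z}\in[\omega_X|_{X_z}]$ are uniformly bounded above for $z\in B''$. Yau's $C^0$ estimate on the fibers gives $\osc_{X_z}u\leq C\ve$.

Consider the fiberwise Monge-Amp\`ere energy
$$E=\frac1{(n+1)V\ve^n}f_*\Big(u\sum_{j=0}^n\omega^j\wedge(\ve\omega_X)^{n-j}\Big).$$
At each point this is the average of $u$ with respect to a probability measure on the fiber, so $|u-E|\leq C\ve$ over $B''$. Moreover
$$(n+1)V\,\ddbar E=\ve^{-n}f_*(\omega^{n+1})-\ve f_*(\omega_X^{n+1}).$$
The first form on the right is semipositive. Its trace is bounded, because $\omega^{n+1}\wedge\beta^{m-1}\leq A^{m-1}\ve^n\mu$. Thus $|\ddbar E|\leq C$ on $B''$. The Poincar\'e lemma and H\"ormander's $L^2$ estimate produce a potential for this form with bounded $L^2(B'')$ norm. After subtracting a pluriharmonic function on $B''$ from $u$, we may therefore assume that $\|E\|_{W^{2,p}(B')}\leq C_p$ for all $p<\infty$. This changes none of $\omega,\ul\omega,v$. Call such solutions normalized.

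Let $\mathcal U\subset C^0(\overline{B'})$ be the set of uniform limits of normalized solutions $u_i$ with $\ve_i\to0$. It is compact, and it consists of psh functions that lie in $W^{2,p}(B')$ for all $p<\infty$. Every sequence of normalized solutions with $\ve_i\to0$ subconverges to an element of $\mathcal U$.\medskip

\noindent\emph{Claim.} Every $u_0\in\mathcal U$ is a smooth solution of \eqref{limit} on $B'$.\medskip

At almost every $z_1$, the function $u_0$ has a second-order Taylor polynomial $P$, and $\ddbar P=(\ddbar u_0)(z_1)\geq0$. Fix $t>0$. For small $s$ and large $i$, the function $u_i-\ve_i\rho-P-t|z-z_1|^2$ has an interior maximum over $B_s(z_1)$. At that point $0<\omega_i\leq\ddbar P+t\beta+\ve_i\omega_F$. Take top powers, use \eqref{vol}, and let $i\to\infty$, $s\to0$ and $t\to0$. This gives $\nu(z_1)\leq(\ddbar P)^m$, so $\ddbar P>0$. The same argument at a minimum of $u_i-\ve_i\rho-P+t|z-z_1|^2$ now gives the reverse inequality. So $(\ddbar u_0)^m=\nu$ almost everywhere. By B\l ocki-Dinew \cite{BD}, a psh solution of class $W^{2,p}$, $p>m(m-1)$, of a Monge-Amp\`ere equation with smooth positive right-hand side is smooth. (For $m=1$ the equation is linear.) This proves the claim.\medskip

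Apply Theorem \ref{t:eps} on $B'$ to each $u_0\in\mathcal U$, obtaining a number $\delta(u_0)$. Finitely many of the sets $\{u:\sup|u-u_0|<\delta(u_0)\}$ cover $\mathcal U$. By subconvergence, they contain all normalized solutions with $\ve$ sufficiently small. Taking the largest of the finitely many resulting constants proves the theorem.
\end{proof}

\section{The asymptotic expansion}\label{s:exp}

\begin{proof}[Proof of Theorem \ref{t:exp}]
We work near $0\in K$ in the analytic trivialization of Section \ref{s:high}. Let $\mathcal E^j=C^{k+j,1/2}(Y,\C)$. Regard $z$ as a point of $\R^{2m}\subset\C^{2m}$, and let $D_t\subset\C^{2m}$ be the polydisc of radius $t$. For holomorphic $a:D_t\to\mathcal E^2$ put $\|a\|_t=\sup_{D_t}\|a\|_{\mathcal E^2}$. We apply \eqref{twosided} and the analytic form of \eqref{ck} on a neighborhood of $K$. They show that $v$, $\ul\omega$ and $\nu/\ul\omega^m$ extend holomorphically to a fixed polydisc $D_{2t_0}$, $t_0\leq1$, with uniform bounds.

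For a function $a$ write $\Omega_a=\omega_X+\ddbar a$. Then
\begin{equation}\label{MR}
\frac{\nu}{\ul\omega^m}\cdot\frac{(\ul\omega+\tau\Omega_a)^N}{\tau^n\mu}=\mathcal M(z,a)+\tau\mathcal R_\tau(a),
\end{equation}
where
$$\mathcal M(z,a)=\binom Nm\frac{\nu\wedge\Omega_a^n}\mu,\qquad\mathcal R_\tau(a)=\frac\nu{\ul\omega^m}\sum_{j=1}^m\binom N{m-j}\tau^{j-1}\frac{\ul\omega^{m-j}\wedge\Omega_a^{n+j}}\mu .$$
The term $\mathcal M(z,a)$ involves only $a|_{X_z}$. It defines a holomorphic map from a neighborhood of $(0,\rho_0)$ in $\C^{2m}\times\mathcal E^2$ to $\mathcal E^0$. Its value at $(0,\rho_0)$ is $1$, and its derivative in $a$ there is $\Delta_Y$. By the implicit function theorem, the system
$$\mathcal M(z,a)+g={\rm const},\qquad\ul a=0$$
has a bounded holomorphic solution $a=\mathcal S(z,g)$ near $\rho_0$, Lipschitz in $g$, for $z\in D_{2t_0}$ and small $g\in\mathcal E^0$. Here we decrease $t_0$ if necessary. For real $z$ and $g$, Calabi's uniqueness theorem says that this is the only solution with $\Omega_a|_{X_z}>0$. In particular $\mathcal S(z,0)=\rho$.

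Put $T_\tau(a)=\mathcal S(z,\tau\mathcal R_\tau(a))$. By \eqref{ma}, the expression \eqref{MR} is constant on fibers when $(\tau,a)=(\ve,v)$. So $v=T_\ve(v)$ for small $\ve$, first for real $z$ and then on $D_{t_0}$. Hence there is a $C_1\geq1$ such that $\|v-\rho\|_{t_0}\leq C_1\ve$ in all cases, and $v=T_\ve(v)$ whenever $\ve\leq1/C_1$.

Fix $L$, and put $\sigma=t_0/(2L)$ and $t_j=t_0-j\sigma$ for $0\leq j\leq L$. The operator $\mathcal R_\tau$ is polynomial in the derivatives of order at most two, with bounded coefficients. By Cauchy's estimates, each $z$-derivative costs a factor $C/\sigma$ when we pass from $D_{t_j}$ to $D_{t_{j+1}}$. Suppose that $\|a-\rho\|_{t_j}\leq\sigma^2$ and $\|b-\rho\|_{t_j}\leq\sigma^2$. Then the derivatives of $a$ and $b$ that enter $\mathcal R_\tau$ are uniformly bounded in $\mathcal E^0$ on $D_{t_{j+1}}$. After increasing $C_1$, independently of $L$, we conclude that for complex $\tau$ with $|\tau|\leq\tau_0:=\sigma^2/C_1$,
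\begin{equation}\label{contract}
\|T_\tau(a)-\rho\|_{t_{j+1}}\leq C_1|\tau|\leq\sigma^2,\qquad\|T_\tau(a)-T_\tau(b)\|_{t_{j+1}}\leq\frac{|\tau|}{\tau_0}\|a-b\|_{t_j}.
\end{equation}

Thus the iterates $a_j(\tau)=T_\tau^j(\rho)$ are defined on $D_{t_j}$ and are holomorphic in $\tau$. By \eqref{contract}, $a_L-a_{L-1}=O(\tau^L)$. So \eqref{MR} with $a=a_L$ is constant on fibers up to $O(\tau^{L+1})$. By the uniqueness in \eqref{formal}, the Taylor coefficients of $a_L$ up to order $L$ are the $v_j=v_j[\ul\omega]$. Since $\|a_L-\rho\|_{t_0/2}\leq1$, the $j$-th Taylor coefficient of $a_L$ has norm at most $\tau_0^{-j}$ for every $j\geq1$.

If $\ve\leq\tau_0/2$, then \eqref{contract} gives $\|v-a_L(\ve)\|_{t_0/2}=\|T_\ve^L(v)-T_\ve^L(\rho)\|_{t_0/2}\leq(\ve/\tau_0)^L$. Adding the tail of the Taylor series,
$$\Big\|v-\sum_{j<L}\ve^jv_j\Big\|_{t_0/2}\leq3(\ve/\tau_0)^L .$$
If $\ve>\tau_0/2$, then the left-hand side is at most $C_1\ve+\sum_{1\leq j<L}(\ve/\tau_0)^j\leq L(2\ve/\tau_0)^L$. Since $\tau_0^{-1}=CL^2$, both bounds have the form $(CL^2\ve)^L$. Cauchy's estimates control the $z$-derivatives on $D_{t_0/4}$, and \eqref{gevrey} follows by covering $K$.
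\end{proof}

\section{The case of compact K\"ahler manifolds}\label{s:compact}

We turn to the setting of Section \ref{s:glob}. If $D$ is empty we replace it by a point; two different choices of this point then cover $B$. We use the $L^\infty$ estimate of Demailly-Pali \cite{DP} and Eyssidieux-Guedj-Zeriahi \cite{EGZ}. \emph{Let $(Z,\omega_Z)$ be a compact K\"ahler manifold mapping holomorphically onto $B$, and let $t\in(0,1]$. Suppose that the volume forms of K\"ahler metrics $\omega_B+t\omega_Z+\ddbar\phi$, normalized to have mass one, have densities bounded in $L^p$ for some $p>1$. Then $\osc\phi$ is bounded independently of $t$.}

By Hironaka's theorem there is a composition of blowups $\ti B\to B$, biholomorphic over $B^\circ$, such that $\ti B$ is smooth and the preimage of $D$ is a divisor $\bigcup_j\{s_j=0\}$. For suitable Hermitian metrics and small $a_j>0$, the function $\sigma=\sum a_j\log|s_j|^2\leq0$ has the property that
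$$\ti\omega=\omega_B+\ddbar\sigma$$
extends from $B^\circ$ to a K\"ahler form on $\ti B$.

For Calabi-Yau fibrations the next lemma is due to Song-Tian \cite{ST}. We adapt their argument to general fibers and volume forms.

\begin{lemma}\label{l:base}
There is a bounded smooth function $\psi_0\geq0$ on $B^\circ$ such that $\omega_0=\omega_B+\ddbar\psi_0$ is K\"ahler and $\omega_0^m=\nu$.
\end{lemma}

\begin{proof}
Write $\nu=F\ti\omega^m$ and $G=\ti\omega^m\wedge\omega_X^n/\mu$. Then $F(z)$ is a constant multiple of $\int_{X_z}G^{-1}\omega_X^n$, so Jensen's inequality gives $\int F^{1+s}\ti\omega^m\leq C\int_XG^{-s}\mu$. Now $G\geq C^{-1}\omega_B^m\wedge\omega_X^n/\mu$. The latter function is locally comparable to a sum of squares of holomorphic functions, not all zero. Hence $F\in L^{1+s}$ for small $s>0$.

Choose a K\"ahler modification $(\ti X,\ti\omega_X)$ of $X$, biholomorphic over $X^\circ$, on which $f$ lifts to a holomorphic map to $\ti B$. Call a tensor \emph{tempered} if its length with respect to $\ti\omega$ or $\ti\omega_X$ is at most $Ce^{-\Lambda\sigma}$ for some $C,\Lambda$. The functions $\mu/\ti\omega_X^N$ and $\mathcal J=\ti\omega^m\wedge\ti\omega_X^n/\ti\omega_X^N$ are smooth on $\ti X$. They are locally comparable to sums of squares of holomorphic functions, and have no zeros on $X^\circ$. By the Nullstellensatz their reciprocals are tempered, and hence so are $F$ and $1/F$. The horizontal lift $\ti\xi$ of a smooth vector field $\xi$ on $\ti B$ is a smooth vector field on $\ti X$ divided by $\mathcal J$, so all its derivatives are tempered. Since $\mathcal L_\xi f_*=f_*\mathcal L_{\ti\xi}$, the tensors $\nabla F$ and $\nabla^2F$ are tempered as well.

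Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. The functions $F_j=\exp(\chi(\sigma+j)\log F)$ are smooth and positive on $\ti B$. For fixed $C,\Lambda$ they satisfy
$$F_j\leq\max(F,1),\qquad F_j+|\Delta_{\ti\omega}\log F_j|\leq Ce^{-\Lambda\sigma}.$$
By Yau's theorem there are K\"ahler metrics $\omega_j=\omega_B+j^{-1}\ti\omega+\ddbar\phi_j$ on $\ti B$ with $\omega_j^m=b_jF_j\ti\omega^m$ and $\inf\phi_j=0$. Here $b_j\to1$, and $\phi_j\leq C$ by the $L^\infty$ estimate. The Aubin-Yau inequality reads
$$\Delta_{\omega_j}\log\tr_{\ti\omega}\omega_j\geq\frac{\Delta_{\ti\omega}\log F_j}{\tr_{\ti\omega}\omega_j}-C_0\tr_{\omega_j}\ti\omega .$$
Let $A=\max(C_0+1,\Lambda)$. The function $\log\tr_{\ti\omega}\omega_j-A(\phi_j-\sigma)$ attains its maximum in $B^\circ$. Since $\Delta_{\omega_j}(\phi_j-\sigma)\leq m-\tr_{\omega_j}\ti\omega$, at that point
$$\tr_{\omega_j}\ti\omega\leq Am+Ce^{-\Lambda\sigma}/\tr_{\ti\omega}\omega_j .$$
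So either $\tr_{\ti\omega}\omega_j\leq e^{-\Lambda\sigma}$ there, or $\tr_{\omega_j}\ti\omega\leq C$, in which case $\tr_{\ti\omega}\omega_j\leq CF_j\leq Ce^{-\Lambda\sigma}$. In both cases the maximum is bounded. Thus $\tr_{\ti\omega}\omega_j\leq Ce^{-A\sigma}$ on $B^\circ$. By the Evans-Krylov and Schauder estimates, a subsequence of $\phi_j$ converges in $C^\infty_{\rm loc}(B^\circ)$ to the desired $\psi_0$.
\end{proof}

Normalize $\psi_\ve$ in \eqref{global} so that $\psi_\ve-\psi_0$ has mean zero on a fixed small ball in $X^\circ$.

\begin{lemma}\label{l:unif}
As $\ve\to0$, we have $\psi_\ve\to\psi_0$ locally uniformly on $X^\circ$.
\end{lemma}

\begin{proof}
By the $L^\infty$ estimate, $|\psi_\ve|\leq C_1$ and $\psi_0\leq C_1$ for some $C_1$. For $t\in(0,\frac12)$ let $\Omega_t=\{t\sigma>-3C_1-5\}\Subset X^\circ$, and define
$$w=(1-t)\psi_0+t\sigma+\ve\rho-\psi_\ve,\qquad\omega_1=(1-t)\omega_0+t\ti\omega+\ve\omega_F,$$
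so that $\omega_\ve=\omega_1-\ddbar w$. In what follows $t$ is fixed and $\ve\to0$. For small $\ve$, the form $\omega_1$ is K\"ahler on $\Omega_t$ and $\ve|\rho|\leq1$ there. By \eqref{vol}, $\omega_1^N\geq((1-t)^m-o(1))\ve^n\mu$ on $\Omega_t$.

The function $w^+=\max(w+C_1+3,0)$ has compact support in $\Omega_t$, is at most $3C_1+4$, and is positive on $\{t\sigma\geq-1\}$. As in \eqref{energy},
$$\frac1N\int_{\Omega_t}|\de w^+|^2_{\omega_1}\omega_1^N\leq\int_{\Omega_t}w^+(\omega_\ve^N-\omega_1^N)\leq C(t+o(1))\ve^n,$$
with $C$ independent of $t$. Let $K\subset B^\circ$ be compact. For small $t$ we have $w^+>0$ and $\omega_1\leq C_K\omega_X$ on $X_K$. Also $\nabla w$ differs from $\nabla(\psi_0-\psi_\ve)$ by at most $C_K(t+\ve)$ there. Hence
$$\limsup_{\ve\to0}\int_{X_K}|\nabla(\psi_\ve-\psi_0)|^2_{\omega_X}\,\mu\leq C_Kt .$$
Since $t$ is arbitrary and $X^\circ$ is connected, the Poincar\'e inequality gives $\psi_\ve\to\psi_0$ in $L^2_{\rm loc}(X^\circ)$. The $\psi_\ve$ are uniformly quasi-psh, so Hartogs' lemma gives $\psi_\ve\leq\psi_0+o(1)$ on $X_K$.

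For the lower bound, fix $t$ again. The set $\{w>t\}\cap\Omega_t$ is relatively compact in $\Omega_t$. For small $\ve$ it lies in $\{\psi_0-\psi_\ve>t/2\}$, so its volume tends to zero. Apply Lemma \ref{l:dg} to $w-t$ on $(\Omega_t,\omega_X)$, with $a=\ve^n$ and with $b,\Lambda$ depending only on $t$. The Sobolev inequality holds because $X\setminus\Omega_t$ has nonempty interior. We get $w\leq t+o(1)$, and therefore $\psi_\ve\geq\psi_0-C_Kt-o(1)$ on $X_K$. Now let $t\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:global}]
Over a small coordinate ball in $B^\circ$ write $\omega_B=\ddbar\phi_B$. Then $u=c_\ve^{-1/m}(\phi_B+\psi_\ve)$ solves \eqref{ma} with parameter $c_\ve^{-1/m}\ve$. By Lemmas \ref{l:base} and \ref{l:unif}, it converges uniformly to the smooth solution $u_0=\phi_B+\psi_0$ of \eqref{limit}. Theorem \ref{t:eps} gives the uniform equivalence and bounds of all orders, hence smooth convergence. The convergence on the fibers follows from Proposition \ref{p:c0} and the bounds on $v$.

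Suppose that $\mu$ is analytic. The metrics $\omega_\ve$ depend only on the class of $\omega_X$. This class contains an analytic K\"ahler form, namely the one whose volume form is proportional to $\mu$. So Theorem \ref{t:eps} gives $\|\omega_\ve\|_{C^k(X_K)}\leq C^{k+1}k!$ for small $\ve$, and the same bound passes to $\omega_0$. Together with convergence in each $C^k$, this proves \eqref{anconv} with $2C$ in place of $C$. The last assertion is Theorem \ref{t:exp}, since neither $v$ nor the terms $\ve^jv_j[\ul\omega]$ change when $\omega$ and $\ve$ are multiplied by the same constant.
\end{proof}

\end{document}
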